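\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\hh}{\hat{h}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\rx}{\mathrm{x}}
\newcommand{\Gdiv}{\Gamma_{\mathrm{div}}}
\newcommand{\Etor}{E_{\mathrm{tors}}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
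\DeclareMathOperator{\im}{Im}
\DeclareMathOperator*{\avg}{avg}

\begin{document}
\title[R\'emond's conjecture over function fields]{An analogue of R\'emond's conjecture for elliptic curves over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A conjecture published by R\'emond in 2017 predicts that if $\Gamma$ is a finite rank group of algebraic points on an elliptic curve without complex multiplication, then the only points of small height over the field generated by all the division points of $\Gamma$ are the division points themselves. We prove this statement, for every $\Gamma$, for non-isotrivial elliptic curves over complex function fields.
\end{abstract}

\maketitle

\section{Introduction}
For a subgroup $\Gamma$ of a divisible abelian group, write $\Gdiv$ for the group of elements having a positive multiple in $\Gamma$. Let $\mathbb{G}$ be the multiplicative group or an elliptic curve without complex multiplication over a number field $k$, and let $\Gamma\subset\mathbb{G}(\bar{k})$ have finite rank. If the rank is positive then $\Gdiv$ has points of arbitrarily small positive height. R\'emond's generalization of Lehmer's conjecture \cite[Conjecture~3.4]{Rem17} implies that adjoining these points creates no other small points:
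\begin{itemize}
\item [(R)] for every finite extension $L$ of $k(\Gdiv)$, the canonical height is bounded below by a positive constant on $\mathbb{G}(L)\setminus\Gdiv$.
\end{itemize}
This is known as the degree one form of the conjecture. For the multiplicative group and $\Gamma$ of rank $0$, it is due to Amoroso--Dvornicich \cite{AD00} and Amoroso--Zannier \cite{AZ00}. For elliptic curves, the basic result in rank $0$ is the following \cite{Hab13}.

\begin{theorem}[Habegger, 2013]
If $E$ is an elliptic curve over $\Q$, then the non-torsion points of $E(\Q(\Etor))$ have N\'eron--Tate height bounded below by a positive constant.
\end{theorem}

Much less is known in positive rank. Following a first example by Amoroso \cite{Amo16}, Conti, Del Corso, Plessis, and Terracini \cite{CDPT26} have treated the multiplicative group when the orders of the roots adjoined involve only finitely many primes. We refer to \cite[Appendix~B]{CD25} for more on the status of the conjecture. As far as we know, (R) has not been established for any $\Gamma$ of positive rank, either over number fields or over function fields.

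For the rest of the paper, $B$ is a smooth connected projective complex curve, $K=\C(B)$, and $E$ is an elliptic curve over $K$ whose invariant $j_E$ is not constant. If $F/K$ is finite and $P\in E(F)$, the N\'eron--Tate height is
$$\hh(P)=\lim_{k\to\infty}\frac{\deg \rx(kP)}{2k^2[F:K]},$$
where $\rx$ is a Weierstrass abscissa and the degree is taken on the curve with function field $F$. By the Lang--N\'eron theorem, $E(F)$ is finitely generated and $\hh$ is positive definite on $E(F)\otimes\R$.

\begin{question}\label{q:1}
Does (R) hold for $E$, with $K$ in place of $k$?
\end{question}

Such a statement does not carry over to function fields automatically. Indeed it fails for the multiplicative group over $\C(t)$. If $\Gamma$ is generated by $t$, then $1+t^{1/n}$ has height $1/n$ and lies in the field generated by $\Gdiv$, but none of its positive powers lies in $\C^*\Gamma$. Our main result is that Question~\ref{q:1} nevertheless has a positive answer in every rank:

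\begin{theorem}\label{thm:main}
Let $\Gamma\subset E(\bar{K})$ be a subgroup of finite rank and let $L$ be a finite extension of $K(\Gdiv)$. There exists $c>0$ such that
$$\hh(P)\geq c\quad\text{for every $P\in E(L)\setminus\Gdiv$}.$$
\end{theorem}

The case $\Gamma=0$ is the analogue of Habegger's theorem. The arguments of \cite{AD00,Hab13} start from a congruence given by a Frobenius element. Since that element is central, the same congruence holds at many places, and the product formula applies. When $\Gamma$ has positive rank, the Galois groups are groups of affine transformations, and a nontrivial homothety is no longer central. We get around this by using the monodromy of the Betti coordinates of a point.

There are 3 steps in the proof. In Section~\ref{sec:betti}, we attach to a point of small height a map from a Galois group to the torus $\R^2/\Z^2$ that is almost equivariant for the monodromy. In Section~\ref{sec:rigidity}, which is the main step and involves no arithmetic, we show that every such map is close to a linear map in the direction of the translations. This allows us to subtract a point of $\Gdiv$ and land in a torsion field, which is treated in Section~\ref{sec:torsion} by reduction modulo two primes. The interplay between heights, Betti coordinates, and monodromy is used in the proof of the geometric Bogomolov conjecture \cite{CGHX21}, and a length--area estimate in the spirit of Lemma~\ref{lem:equivariant} appears in \cite{JSX26}. Expansion of monodromy groups was used to study towers of curves in \cite{EHK12}. Section~\ref{sec:torsion} adapts the Frobenius argument and the ramified descent of \cite{AD00,Hab13}, as well as the averaging method of \cite{HS90}.

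\section{Betti coordinates of conjugate points}\label{sec:betti}
Since we may enlarge $K$ in Theorem~\ref{thm:main}, we assume throughout that $E[3]\subset E(K)$, so that $E$ is semistable. Let $S\neq\emptyset$ be the set of poles of $j_E$, let $N_s$ be the order of the pole at $s\in S$, and put $d=\sum_s N_s$. Then $E$ extends to an elliptic scheme over $U=B\setminus S$.

Write $\T=\R/\Z$ and $\be(y)=\exp(2\pi\sqrt{-1}\,y)$. We use $|\cdot|$ both for the sup norm on $\R^k$ and for the induced distance to $0$ on $\T^k$. If $f$ maps a probability space to $\T^k$, then $\|f\|$ is the mean of $|f|$. Finite sets carry the uniform measure, and $\avg$ denotes the average.

Let $\tilde{U}$ be the universal cover of $U$ and let $\pi_1$ be its group of deck transformations. Let $M$ be the union of the function fields of the connected finite \'etale covers of $U$, regarded as a field of meromorphic functions on $\tilde{U}$. The group $\pi_1$ acts on $M$. In this section $F\subset M$ is a finite Galois extension of $K$ and $X=\Gal(F/K)$, which is a quotient of $\pi_1$. Implied constants never depend on $F$ or on the points under consideration.

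Fix a basis of periods over $\tilde{U}$, so that the fibers become $\C/(\Z+\Z\tau)$ with $\im\tau>0$. Since $\tau$ is not constant, we may identify $\tilde{U}$ with the unit disc. A point $P\in E(M)$ has a holomorphic logarithm $z=b_1+b_2\tau$ on $\tilde{U}$ with $b_1,b_2$ real. Its \emph{Betti map} $b_P=(b_1,b_2):\tilde{U}\rightarrow\R^2$ is unique up to adding a vector of $\Z^2$. The monodromy representation $A:\pi_1\rightarrow\SL_2(\Z)$ satisfies
\begin{equation}\label{eq:monodromy}
b_{\sigma P}\equiv A(\sigma)\,b_P\circ\sigma^{-1}\bmod \Z^2.
\end{equation}
Its image $G$ has finite index in $\SL_2(\Z)$, because $U$ dominates the modular curve of level $3$. Fix a disc $\Delta$ with compact closure in $\tilde{U}$ and let $\bar{b}(P)\in\T^2$ be the class of the mean of $b_P$ over $\Delta$. The map $\bar{b}$ is a homomorphism. For $P\in E(F)$, define
$$\beta_P:\ X\rightarrow\T^2,\qquad \beta_P(x)=\bar{b}(xP).$$

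Put $\omega_P=db_1\wedge db_2$. The form $db_1+\tau\,db_2=dz-b_2\,d\tau$ has type $(1,0)$. It follows that in any holomorphic coordinate, $\omega_P$ has density $\im\tau\cdot|\nabla b_2|^2$ and $|\nabla b_1|=|\tau|\,|\nabla b_2|$, where gradients are measured in the Euclidean norm. By \cite[Theorem~3.2]{CDMZ22}, the integral of $\omega_P$ over the cover of $U$ with function field $F$ is $[F:K]\hh(P)$, up to an absolute normalizing factor. Hence if $\Omega\subset\tilde{U}$ is at most $k$-to-one over $U$, then
\begin{equation}\label{eq:area}
\avg_{x\in X}\int_{\Omega}\omega_{xP}\ll k\,\hh(P).
\end{equation}
For a disc $\Omega\supset\Delta$ with compact closure in $\tilde{U}$, the Poincar\'e inequality now gives
\begin{equation}\label{eq:poincare}
\avg_{x\in X}\int_{\Omega}\bigl|b_{xP}-(\text{mean of $b_{xP}$ over $\Delta$})\bigr|^2\ll_{\Omega}\hh(P).
\end{equation}

Letting $\pi_1$ act on $X$ by left multiplication, we obtain:

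\begin{lemma}\label{lem:equivariant}
For $\sigma\in\pi_1$ and $P\in E(F)$, we have $\|\beta_P\circ\sigma-A(\sigma)\beta_P\|\ll_{\sigma}\hh(P)^{1/2}$.
\end{lemma}
\begin{proof}
By \eqref{eq:monodromy}, $\beta_P(\sigma x)$ is the image under $A(\sigma)$ of a mean of $b_{xP}$ over $\sigma^{-1}\Delta$, taken with respect to a fixed bounded density. Apply \eqref{eq:poincare} to a disc containing $\Delta\cup\sigma^{-1}\Delta$, and use the Cauchy--Schwarz inequality.
\end{proof}

For each $s\in S$, fix a small punctured disc around $s$ and a component of its preimage in $\tilde{U}$. This determines a place $v_s$ of $M$. Its inertia group is topologically generated by a generator $\sigma_s$ of the stabilizer of the component. For a suitable disc and after a change of basis of the periods, the new period ratio $\tau_s$ identifies the component with a half-plane $\{\im\tau_s>Y\}$, on which $\sigma_s$ is translation by $\pm N_s$. The matrix $A(\sigma_s)$ is conjugate to $\left(\begin{smallmatrix}1&\pm N_s\\0&1\end{smallmatrix}\right)$, and $q=\be(\tau_s)$ is the Tate parameter. If $P\in E(M)$ corresponds to $w \bmod q^{\Z}$ under the Tate uniformization, put $\alpha_s(P)=v_s(w)/v_s(q)\in\T$. Then $\alpha_s$ is a homomorphism and $\alpha_s(\sigma_sP)=\alpha_s(P)$.

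Let $B_2$ be the function on $\T$ given by $y^2-y+1/6$ for $y\in[0,1]$. The N\'eron local height is non-negative at a place of good reduction, and is at least $\frac12B_2(v(w)/v(q))v(q)$ at a place $v$ of multiplicative reduction \cite[Theorems~VI.4.1 and VI.4.2]{Sil94}. Summing over the places of $F$ yields
\begin{equation}\label{eq:neron}
\hh(Q)\geq\frac12\sum_{s\in S}N_s\avg_{x\in X}B_2(\alpha_s(xQ))\quad\text{for every $Q\in E(F)\setminus\{0\}$}.
\end{equation}

\begin{lemma}\label{lem:no concentration}
There exists $C_1>0$ depending only on $E/K$ and the choices above such that $\hh(Q)^{1/2}+\|\beta_Q\|\geq C_1$ for every $Q\in E(F)\setminus\{0\}$.
\end{lemma}
\begin{proof}
Fix $s\in S$, let $e$ be its ramification index in $F$, and write $\tau_s=t+\sqrt{-1}\,y$. Let $z_x$ be a logarithm of $xQ$ for the lattice $\Z+\Z\tau_s$ and put $\varphi_x=(\im z_x)/y$. This is the second Betti coordinate in the new basis, so $\varphi_x\equiv\psi_s(b_{xQ})\bmod\Z$ for a fixed integral linear form $\psi_s$.

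The function $w=\be(z_x)$ is holomorphic and non-vanishing in the parameter $\be(\tau_s/(eN_s))$ on a punctured disc, and it is meromorphic at the center since $xQ$ is algebraic. Hence $z_x-a_x\tau_s$ is a power series in this parameter for some real $a_x\equiv\alpha_s(xQ)\bmod\Z$. Therefore
$$\varphi_x-a_x=\sum_{k\in\Z}c_kf_k(y)\,\be\left(\frac{kt}{eN_s}\right),\qquad f_k(y)=\frac1y\exp\left(-\frac{2\pi|k|y}{eN_s}\right).$$
We have $-yf_k'\geq f_k$, hence $y(f_k')^2\geq -f_kf_k'$, hence $f_k(y_0)^2\leq2\int_{y_0}^{\infty}y(f_k')^2\,dy$. Parseval's identity gives, for $y_0>Y$:
$$\int_0^{eN_s}\bigl(\varphi_x(t+\sqrt{-1}\,y_0)-a_x\bigr)^2\,dt\leq2\int_{0\leq t<eN_s,\ y\geq y_0}\omega_{xQ}.$$
The strip on the right is $e$-to-one over its image in $U$. Modulo $\Z$, translating $\varphi_x$ by $N_s$ amounts to replacing $x$ by $\sigma_s^{\pm1}x$, which does not change $\alpha_s(xQ)$. Averaging over $x$, using \eqref{eq:area}, and dividing by $e$, we get
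$$\avg_{x\in X}\int_0^{N_s}\bigl|\varphi_x(t+\sqrt{-1}\,y_0)-\alpha_s(xQ)\bigr|^2\,dt\ll\hh(Q),$$
where the difference is now taken in $\T$. Integrate over $y_0\in[Y+1,Y+2]$ and apply \eqref{eq:poincare} to a disc containing $\Delta$ and the resulting rectangle. This shows that
$$\avg_{x\in X}\bigl|\alpha_s(xQ)-\psi_s(\beta_Q(x))\bigr|\ll\hh(Q)^{1/2}.$$
Since $B_2(\alpha)\geq1/6-|\alpha|$, inequality \eqref{eq:neron} gives $\hh(Q)\geq d/12-O(\hh(Q)^{1/2}+\|\beta_Q\|)$, and the lemma follows.
\end{proof}

Now let $\gamma_1,\ldots,\gamma_r\in E(K)$ be linearly independent over $\Z$, fix their logarithms, and put
$$u_j(\sigma)=A(\sigma)\,b_{\gamma_j}\circ\sigma^{-1}-b_{\gamma_j}\in\Z^2.$$
Then $(u_1,\ldots,u_r,A)$ is a homomorphism from $\pi_1$ to $H=(\Z^2)^r\rtimes\SL_2(\Z)$. Let $\Pi$ be its image and let $\Sigma$ be a finite generating set of $\Pi$. We also write $u_j$ and $A$ for the coordinates on $H$.

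Let $\gamma_j/n\in E(M)$ be the point with Betti map $b_{\gamma_j}/n$, and put $F_n=K(E[n],\gamma_1/n,\ldots,\gamma_r/n)$. The torsion point $\sigma(\gamma_j/n)-\gamma_j/n$ has Betti map $u_j(\sigma)/n$. Hence $X_n=\Gal(F_n/K)$ is the reduction of $\Pi$ modulo $n$, and $\beta_{\gamma_j/n}$ differs by a constant from the map
$$\theta_j:\ X_n\rightarrow\T^2,\qquad\theta_j(x)=u_j(x)/n.$$

\begin{proposition}\label{prop:monodromy}
The following hold:
\begin{itemize}
\item [(a)] $\Pi$ has finite index in $H$. In particular, it contains $(m\Z^2)^r$ for some $m\geq1$.
\item [(b)] There exists $C_2>0$ such that for every $n$ and every $W\subset X_n$:
$$\min\{\#W,\ \#(X_n\setminus W)\}\leq C_2\sum_{h\in\Sigma}\#(hW\,\triangle\,W).$$
\end{itemize}
\end{proposition}
\begin{proof}
For part (a), the group $\Pi\cap(\Z^2)^r$ is stable under $G$, which acts absolutely irreducibly on $\Q^2$. So it spans $\Q^2\otimes W_0$ for a subspace $W_0\subseteq\Q^r$. If $W_0\neq\Q^r$, then some nontrivial integral combination of the $\gamma_j$ has a logarithm that is invariant under $\ker A$. This contradicts the theorem of Corvaja and Zannier \cite{CZ21} (see also \cite[Theorem~1.9]{Tro24}) that $\ker A$ acts on the logarithms of a non-torsion section of a non-isotrivial elliptic scheme through a group isomorphic to $\Z^2$.

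Part (b) says that $\Pi$ has property $(\tau)$ with respect to the kernels of reduction modulo $n$. For $H$ itself, this follows from Selberg's theorem \cite{Sel65} and the relative property (T) of the pair $(\Z^2\rtimes\SL_2(\Z),\Z^2)$ \cite[Section~4.2]{BHV08}. Indeed, an almost invariant function is close to one that is invariant under all translations, and then close to a constant. Property $(\tau)$ for a family of normal subgroups passes to their intersections with a subgroup of finite index \cite[Theorem~8]{AE12}.
\end{proof}

\section{A rigidity result for almost equivariant maps}\label{sec:rigidity}
We keep the notation of Proposition~\ref{prop:monodromy}, which is all that will be used in this section. The \emph{defect} of a map $\beta:X_n\rightarrow\T^2$ is the maximum of $\|\beta\circ h-A(h)\beta\|$ over $h\in\Sigma$. Since $\theta_j\circ h=A(h)\theta_j+u_j(h)/n$, the map $a\theta_j$ has defect $O(|a|/n)$ for $a\in\Z$.

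\begin{theorem}\label{thm:rigidity}
For every $\eta>0$ there exists $\delta>0$ with the following property. Let $m\mid n$, let $1\leq j\leq r$, and let $\beta:X_n\rightarrow\T^2$ have defect at most $\delta$. Then there is an integer $a$ with $|a|\leq2\eta n$ such that
$$\|(\beta-a\theta_j)\circ v-(\beta-a\theta_j)\|\leq\eta$$
for every $v$ in the $j$-th factor of $(m\Z^2)^r$.
\end{theorem}

The hypothesis controls only the short translations, while the conclusion concerns all of them. We will choose $a$ so that the conclusion holds up to the largest possible scale, and then study the limit at that scale. Let $e_1,e_2$ be the standard basis of $\Z^2$, and fix $t\geq1$ such that $g^t\in G$ for every $g\in\SL_2(\Z)$.

\begin{lemma}\label{lem:unipotent}
Let $e\in\Z^2$ be primitive and let $\nu$ be a probability measure on $\T^2$ that is invariant under the stabilizer of $e$ in $G$. Then $\nu(\T^2\setminus\T e)\ll_{e,t}\int|y|\,d\nu(y)$.
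\end{lemma}
\begin{proof}
After a change of basis, $e=e_1$ and $\nu$ is invariant under $(y_1,y_2)\mapsto(y_1+ty_2,y_2)$. Thus $\int\be(y_1)\,d\nu=\int\be(y_1+kty_2)\,d\nu$ for every $k$. Averaging over $k$ gives
$$\nu(\{ty_2=0\})\geq\left|\int\be(y_1)\,d\nu\right|\geq1-2\pi\int|y|\,d\nu.$$
Finally, $|y|\geq1/t$ whenever $ty_2=0$ and $y_2\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigidity}]
Implied constants depend only on $\Pi$, $\Sigma$, and $m$, and we may assume that $\eta$ is small in terms of these. Write $\theta=\theta_j$ and $n'=n/m$. For $u\in\Z^2$, let $T_u$ be left multiplication by the element $mu$ of the $j$-th factor, and put $D_uf=f\circ T_u-f$. We have
$$hT_uh^{-1}=T_{A(h)u}\quad\text{for $h\in\Pi$},\qquad D_u(a\theta)=au/n'.$$
Let $R(f)$ be the least value of $|u|$ for which $\|D_uf\|>\eta$, with $R(f)=\infty$ if there is no such $u$. If $R(f)$ is finite then $R(f)\leq n'$. Also $R(\beta-a\theta)$ depends only on $a \bmod n'$. It suffices to find $a$ with $R(\beta-a\theta)=\infty$, since for $|a|\leq n'/2$ the choice $u=e_1$ then gives $|a|/n'\leq\eta+O(\delta)$.

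Suppose that there are maps $\beta_i:X_{n_i}\rightarrow\T^2$ with defects $\delta_i\to0$ such that $R(\beta_i-a\theta)$ is finite for every $a$. Since $\|D_u\beta_i\|\ll|u|\delta_i$, we have $R(\beta_i)\to\infty$. Choose $a_i$ with $|a_i|\leq n_i'/2$ such that $R_i=R(\beta_i-a_i\theta)$ is maximal. For $0\leq k<R(\beta_i)$, the number $ka_i/n_i'$ is within $2\eta$ of an integer. As $\eta<1/8$, induction on $k$ gives $k|a_i|/n_i'\leq2\eta$ in this range, so $a_i/n_i\to0$. We may therefore replace $\beta_i$ by $\beta_i-a_i\theta$. The defects still tend to $0$, and now
\begin{equation}\label{eq:maximal}
R_i=R(\beta_i)\to\infty,\qquad R(\beta_i-a\theta)\leq R_i\quad\text{for every $a\in\Z$}.
\end{equation}

Choose a finite set $\cF$ of primitive vectors such that $e_1$ is joined to $e_2$, and to $A(h)e_1$ for each $h\in\Sigma$, by a chain in $\cF$ in which any two consecutive terms form a basis of $\Z^2$ and have their sum in $\cF$. Such chains exist by the Euclidean algorithm. Fix $J$ larger than $t$ and larger than $|e|$ for all $e\in\cF$, and put $\rho_i=\lfloor R_i/J\rfloor$.

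From here on, limits are taken along a non-principal ultrafilter. Let $X_\infty$ be the ultraproduct of the sets $X_{n_i}$ with its Loeb probability measure (see \cite{ES12}). Integrals commute with limits of uniformly bounded functions, and every measurable set agrees up to a null set with an ultraproduct of subsets. So the inequality in Proposition~\ref{prop:monodromy}(b) holds for the measures of subsets of $X_\infty$. In particular, $\Pi$ acts ergodically. The map $\beta=\lim\beta_i$ satisfies $\beta\circ h=A(h)\beta$ almost everywhere for each $h\in\Pi$.

Let $\Lambda$ be the group of sequences $u=(u^{(i)})$ in $\Z^2$ for which $\bar{u}=\lim u^{(i)}/\rho_i$ exists in $\R^2$. We regard $e\in\Z^2$ as the element $(\rho_ie)$ of $\Lambda$. Each $u\in\Lambda$ defines a measure-preserving bijection $T_u$ of $X_\infty$. The maps $c_u=\beta\circ T_u-\beta$ satisfy $\|c_u\|\leq\eta$ when $|\bar{u}|<J$, and almost everywhere we have
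\begin{equation}\label{eq:cocycle}
c_{u+u'}=c_u\circ T_{u'}+c_{u'},\qquad c_{A(h)u}\circ h=A(h)c_u.
\end{equation}

\emph{Step 1. There exists $\lambda\in\R$ such that the maps $c_u'=c_u-\lambda\bar{u}$ satisfy}
\begin{equation}\label{eq:uniform}
\|c_u'\|\ll\eta\quad\text{for every $u\in\Lambda$}.
\end{equation}
Say that an identity holds \emph{mostly} if it holds off a set of measure $O(\eta)$. For $e\in\cF$, the distribution of $c_e$ is invariant under the stabilizer of $e$ by \eqref{eq:cocycle}. By Lemma~\ref{lem:unipotent}, there is a measurable $\lambda_e:X_\infty\rightarrow\T$ such that $c_e=\lambda_ee$ mostly. If $e,e'$ are consecutive terms of one of our chains, then mostly
$$\lambda_{e+e'}(e+e')=\lambda_ee+(\lambda_{e'}\circ T_e)e'.$$
Since $e,e'$ is a basis, we get $\lambda_{e+e'}=\lambda_e$ mostly, and by symmetry $\lambda_e=\lambda_{e'}$ mostly. For $h\in\Sigma$, the second identity in \eqref{eq:cocycle} gives $\lambda_{A(h)e_1}\circ h=\lambda_{e_1}$ mostly. Hence $\lambda_{e_2}=\lambda_{e_1}$ and $\lambda_{e_1}\circ h=\lambda_{e_1}$ mostly.

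Regard $\lambda_{e_1}$ as taking values in $[-1/2,1/2)$ and let $\lambda$ be a median. The sets $\{\lambda_{e_1}<\lambda\}$ and $\{\lambda_{e_1}>\lambda\}$ have measure at most $1/2$, so Proposition~\ref{prop:monodromy}(b) shows that they have measure $O(\eta)$. Thus $c'_{e_1}$ and $c'_{e_2}$ mostly vanish, and $\|c_{e_1}\|\leq\eta$ gives $|\lambda|\leq2\eta$.

The maps $c'_u$ also satisfy \eqref{eq:cocycle}. Hence $c'_e$ mostly vanishes for every $e\in Ge_1\cup Ge_2$, with a constant independent of $e$. Since
$$(kt,k't)=\bigl((kt,1)-e_2\bigr)+\bigl((1,k't)-e_1\bigr)$$
with $(kt,1)\in Ge_2$ and $(1,k't)\in Ge_1$, the same holds for every $e\in t\Z^2$. Any $u\in\Lambda$ can be written as $e+u'$ with $e\in t\Z^2$ and $|\bar{u}'|\leq t$, and then $\|c'_{u'}\|\leq\eta+t|\lambda|$. This proves \eqref{eq:uniform}.

\emph{Step 2. There exist integers $a_i'$ with $\lim a_i'\rho_i/n_i'=\lambda$.} Let $\kappa=\lim n_i'/\rho_i\in[J,\infty]$. If $\kappa=\infty$, take an integer nearest to $\lambda n_i'/\rho_i$. Otherwise, for every $k\in\Z$ the sequence $u=(kn_i'e_1)$ lies in $\Lambda$ and acts trivially, so that $c_u'=-k\lambda\kappa e_1$. By \eqref{eq:uniform}, all multiples of $\lambda\kappa$ are within $O(\eta)$ of $\Z$. Hence $\lambda\kappa\in\Z$, and we take $a_i'=\lambda\kappa$.

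Put $\beta'=\lim(\beta_i-a_i'\theta)$, so that $\beta'\circ T_u-\beta'=c'_u$. Since $\rho_i\to\infty$, we have $\lim a_i'/n_i=0$. Hence $\beta'\circ h=A(h)\beta'$ almost everywhere for each $h\in\Pi$.

\emph{Step 3. For each $u\in\Lambda$, we have $c_u'=0$ almost everywhere.} Let $\cJ$ be the $\sigma$-algebra of sets that are $\Lambda$-invariant up to null sets, and let $\mu_x$, for $x\in X_\infty$, be the conditional distribution of $\beta'$ given $\cJ$. Since $\Pi$ normalizes the action of $\Lambda$, we have $\mu_{hx}=A(h)_*\mu_x$ almost everywhere. Let $\nu$ be the image of $\int\mu_x\otimes\mu_x\,dx$ under $(y,y')\mapsto y-y'$. It is a $G$-invariant probability measure on $\T^2$.

For $k\in\Z^2$, put $f_k=\be(k\cdot\beta')$ and let $f_k^{\Lambda}$ be its orthogonal projection to the $\Lambda$-invariant vectors of $L^2(X_\infty)$. Then
$$\int\be(k\cdot y)\,d\nu=\langle f_k^{\Lambda},f_k\rangle,\qquad\int\be(k\cdot c_u')=\langle f_k\circ T_u,f_k\rangle.$$
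In a unitary representation, the projection of a vector to the invariants is the element of least norm in the closed convex hull of its orbit. Applying this to finite tuples of the $f_k$, we see that $\nu$ is a weak limit of convex combinations of the distributions of the $c_u'$. So $\int|y|\,d\nu\ll\eta$ by \eqref{eq:uniform}. Lemma~\ref{lem:unipotent} for $e_1$ and $e_2$ now yields
$$\int\mu_x(\{\beta'(x)\})\,dx=\nu(\{0\})\geq1-O(\eta)>\frac12.$$
The set on which $\mu_x(\{\beta'(x)\})>1/2$ therefore has positive measure. It is $\Pi$-invariant, so it has full measure. Thus $\beta'(x)$ is almost always the unique atom of $\mu_x$ of mass greater than $1/2$. Hence $\beta'$ is $\cJ$-measurable, which proves Step~3.

On the other hand, \eqref{eq:maximal} provides vectors $u^{(i)}$ with $|u^{(i)}|\leq R_i$ and $\|D_{u^{(i)}}(\beta_i-a_i'\theta)\|>\eta$. They form an element $u\in\Lambda$ with $\|c_u'\|\geq\eta$, contradicting Step~3.
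\end{proof}

\section{Small points over the torsion field}\label{sec:torsion}
The remaining ingredient is the following:

\begin{theorem}\label{thm:torsion}
There exists $C_3>0$ such that every $P\in E(K(\Etor))$ with $\hh(P)<C_3$ has a positive multiple in $E(K)$.
\end{theorem}

We first work in positive characteristic, where a Frobenius element is available.

\begin{lemma}\label{lem:char p}
Let $E_0$ be a non-isotrivial elliptic curve over the function field $K_0$ of a curve $B_0$ over $\bar{\F}_p$, with good supersingular reduction at a point $b$. There exists $C_4>0$ such that $\hh(P)\geq C_4$ for every $n$ prime to $p$ and every non-torsion $P\in E_0(K_0(E_0[n]))$.
\end{lemma}
\begin{proof}
Choose an even power $q$ of $p$ such that $B_0$, $E_0$, and $b$ are defined over $\F_q$ and the $q$-Frobenius of the fiber at $b$ is multiplication by $\sqrt{q}$. The field $F_0=K_0(E_0[n])$ is Galois over $\F_q(B_0)$ and unramified at $b$, with $[F_0:K_0]$ places above $b$. The Frobenius element at any one of these places acts as the $q$-th power on $\bar{\F}_p$ and as $\sqrt{q}$ on $E_0[n]$. So it is the same element $\sigma$ for all of them, and $Q=\sigma P-\sqrt{q}\,P$ reduces to $0$ at all of them. We have
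$$(\sqrt{q}-1)^2\,\hh(P)\leq\hh(Q)\leq(\sqrt{q}+1)^2\,\hh(P),$$
so $Q$ is not torsion. In the formal group, multiplication by $p$ is a power series in the $p$-th power of the parameter. Hence, for an equation with good reduction at $b$, the function $\rx(p^kQ)$ has a pole of order at least $2p^k$ at each place above $b$. Comparing the naive and canonical heights gives $p^k\leq p^{2k}\hh(Q)+O_{E_0}(1)$. It remains to fix a sufficiently large $k$.
\end{proof}

\begin{proposition}\label{prop:prime to p}
For infinitely many primes $p$, there exists $C_5(p)>0$ such that $\hh(P)\geq C_5(p)$ for every $n$ prime to $p$ and every non-torsion $P\in E(K(E[n]))$.
\end{proposition}
\begin{proof}
Over some finitely generated ring $\cA\subset\C$, the curve $B$ has a smooth projective model $\cB$ with geometrically connected fibers, $S$ extends to disjoint sections with complement $\cU$, and $E$ extends to an elliptic scheme $\cE$ over $\cU$ whose $j$-invariant $\cU\rightarrow\mathbb{A}^1_{\cA}$ is finite. By \cite{Cas76}, $\cA$ embeds in $\Z_p$ for infinitely many $p$. Fix such an embedding and extend it to a field isomorphism $\C\cong\bar{\Q}_p$. The geometric special fiber gives an elliptic curve $E_0/K_0$. Its $j$-invariant takes every value at a point of good reduction, so Lemma~\ref{lem:char p} applies to it.

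Let $\cO$ be the ring of integers of a finite extension of the maximal unramified extension of $\Q_p$. We use Grothendieck's specialization theorem \cite[Expos\'e~XIII]{SGA1} in the following form:
\begin{itemize}
\item [(Sp)] a connected finite \'etale $\cU_{\cO}$-scheme has connected special fiber and connected geometric generic fiber.
\end{itemize}
Tameness along the boundary is automatic here, as the generic points of the boundary have characteristic $0$. Abhyankar's lemma then shows that the normalization of $\cB_{\cO}$ in such a cover is smooth and proper over $\cO$, which gives (Sp).

Let $\cV$ be a connected component of the scheme of bases of $\cE[n]$ over $\cU_{\cO}$. By (Sp), its geometric generic fiber and its special fiber have function fields $F=K(E[n])$ and $F_0=K_0(E_0[n])$, and $[F:K]=[F_0:K_0]$. Take $\cO$ so large that $P$ is defined over the function field of $\cV$. Since $\cV$ is regular, $P$ extends to a section of $\cE$ over $\cV$ \cite[Corollary~8.4/6]{BLR90}. Let $P_0\in E_0(F_0)$ be its reduction.

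Suppose that $kP_0=0$ for some $k\geq1$, and let $l$ be a positive integer prime to $p$. The scheme $[l]^{-1}(kP)$ is finite \'etale over $\cV$, and its special fiber has the zero section as a connected component. By (Sp), it has a component of degree $1$ over $\cV$, so $kP\in lE(F)$. This holds for every such $l$ and $E(F)$ is finitely generated, so $P$ is torsion, a contradiction. Hence $P_0$ is not torsion.

The degree of a rational function does not increase under reduction, so $\deg\rx(kP_0)\leq\deg\rx(kP)$ for every $k\geq1$. Therefore $\hh(P)\geq\hh(P_0)\geq C_4$.
\end{proof}

To remove the condition $p\nmid n$, we use the inertia at the points of $S$.

\begin{lemma}\label{lem:inertia}
For every $k\geq1$ there exists $C_6(k)>0$ with the following property. Let $F\subset M$ be finite and Galois over $K$. Suppose that $\nu\in\Gal(F/K)$ has at most $k$ conjugates, one of which is a power of $\sigma_s$ for some $s\in S$. If $Q\in E(F)$ and $\hh(Q)<C_6(k)$, then $\nu Q-Q$ is torsion.
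\end{lemma}
\begin{proof}
Put $Q'=\nu Q-Q$. For a proportion at least $1/k$ of the elements $x\in\Gal(F/K)$, the conjugate $x\nu x^{-1}$ is a power of $\sigma_s$, and then $\alpha_s(xQ')=0$. Let $l=2dk$. Since $B_2$ has non-negative Fourier coefficients, the sum of $B_2((i-i')\alpha)$ over $1\leq i\neq i'\leq l$ is at least $-l/6$ for every $\alpha$. It equals $(l^2-l)/6$ for $\alpha=0$. If $Q'$ is not torsion, we sum \eqref{eq:neron} over the points $(i-i')Q'$ to get
$$4l^4\,\hh(Q)\geq l^4\,\hh(Q')\geq\frac{l^2}{12k}-\frac{dl}{12}=\frac{dl}{12}.$$
So we may take $C_6(k)=d/(48l^3)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torsion}]
The group $\Gal(K(\Etor)/K)$ is the closure of $G$ in $\SL_2(\hat{\Z})$. It is open, so it has $\SL_2(\Z_p)$ as a direct factor for every large $p$. Fix $s\in S$ and two distinct primes $p,\ell\geq5$ that have this property, do not divide $N_s$, and satisfy Proposition~\ref{prop:prime to p}. Put
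$$C_3=\frac14\min\{C_5(p),\ C_5(\ell),\ C_6(p^3),\ C_6(\ell^3)\}.$$
Let $P\in E(K(E[n]))$ with $\hh(P)<C_3$. The Galois group of $K(E[n])/K$ is a product $X^{(p)}\times X^{(\ell)}\times X'$, where $X^{(p)}$ and $X^{(\ell)}$ are the images of $\SL_2(\Z_p)$ and $\SL_2(\Z_\ell)$, and $X'$ comes from the other primes.

We claim that if $\rho\in X^{(\ell)}\times X'$ has order prime to $p$, then $Q=\rho P-P$ is torsion. Note that $\hh(Q)<4C_3$. Write $n=p^an_0$ with $p\nmid n_0$. By Proposition~\ref{prop:prime to p}, it is enough to show that $Q$ is defined over $K(E[n_0])$. By descending induction, suppose that $Q$ is defined over $K(E[p^bn_0])$ with $1\leq b\leq a$. We must show that $Q$ is fixed by
$$\cN=\Gal\bigl(K(E[p^bn_0])/K(E[p^{b-1}n_0])\bigr)=\ker\bigl(\SL_2(\Z/p^b)\rightarrow\SL_2(\Z/p^{b-1})\bigr).$$
This normal subgroup has order at most $p^3$, and $\sigma_s^{p^{b-1}n_0}$ is an element of order $p$ in it. The conjugates of this element generate $\cN$. Indeed $\cN=\SL_2(\F_p)$ if $b=1$, and $\cN$ is the irreducible adjoint representation of $\SL_2(\F_p)$ if $b\geq2$.

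Lift one of these conjugates to an element $\nu\in X^{(p)}$, necessarily of $p$-power order. By Lemma~\ref{lem:inertia}, the point $Z=(\nu-1)(\rho-1)P$ is torsion. As $\nu$ and $\rho$ commute, $Z$ is killed by the sum of the powers of $\rho$ and by the sum of the powers of $\nu$. Now $\rho$ fixes the $p$-primary part of $Z$ and has order prime to $p$, so that part is $0$. Likewise $\nu$ fixes the prime-to-$p$ part of $Z$ and has $p$-power order, so that part is $0$ too. Hence $\nu Q=Q$, which proves the claim.

The claim also holds with $p$ and $\ell$ interchanged. The groups $X^{(p)}$ and $X^{(\ell)}$ are generated by elements of $p$-power and $\ell$-power order respectively, and $X'$ is generated by elements of prime power order. So the whole Galois group fixes $P$ modulo torsion. Therefore $[K(E[n]):K]P$ differs by a torsion point from the trace of $P$, which lies in $E(K)$.
\end{proof}

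\section{Small points over the division field}\label{sec:division}
We now combine the previous 3 sections.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Enlarging $K$ only rescales the height. So we may assume that $E[3]\subset E(K)$, that $L=K(\Gdiv)$, and that $\Gamma\cap E(K)$ contains a basis $\gamma_1,\ldots,\gamma_r$ of $\Gamma\otimes\Q$. Let $m$ be as in Proposition~\ref{prop:monodromy}(a). Then $L$ is the union of the fields $F_n$ with $m\mid n$. Put $K'=F_m$, and let $C_3'$ be the constant of Theorem~\ref{thm:torsion} for $K'$, with heights still normalized relative to $K$. Choose $\epsilon>0$ and then $\eta>0$ such that
$$2\epsilon<\min\{C_1/4,\ (C_3')^{1/2}\},\qquad r\eta<C_1/4,\qquad 2\eta\sum_{j=1}^r\hh(\gamma_j)^{1/2}<\epsilon.$$

Let $P\in E(F_n)$ have height less than a sufficiently small constant $c\leq\epsilon^2$ that does not depend on $n$. By Lemma~\ref{lem:equivariant}, Theorem~\ref{thm:rigidity} applies to $\beta_P$ for each $j$ and gives integers $a_1,\ldots,a_r$. Put
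$$P'=P-\sum_{j=1}^ra_j(\gamma_j/n).$$
Since $|a_j|\leq2\eta n$, we have $\hh(P')^{1/2}<2\epsilon$. Let $V\subset X_n$ be the image of $(m\Z^2)^r$. It is a normal subgroup, and its fixed field is $K'(E[n])$. Up to a constant, $\beta_{P'}$ equals $\beta_P-\sum_ja_j\theta_j$, and $\theta_j$ is invariant under every factor of $(m\Z^2)^r$ other than the $j$-th. Hence
$$\|\beta_{P'}\circ v-\beta_{P'}\|\leq r\eta\quad\text{for every $v\in V$}.$$

For $v\in V$, put $Q_v=vP'-P'$. We have $\hh(Q_v)^{1/2}<C_1/2$ and $\beta_{Q_v}(x)=\beta_{P'}(xv)-\beta_{P'}(x)$. Since $xV=Vx$, we get
$$\avg_{v\in V}\|\beta_{Q_v}\|=\avg_{v\in V}\|\beta_{P'}\circ v-\beta_{P'}\|<C_1/4.$$
By Lemma~\ref{lem:no concentration}, $\|\beta_{Q_v}\|>C_1/2$ whenever $Q_v\neq0$. So $P'$ is fixed by more than half of the elements of $V$, and hence by all of $V$. Thus $P'\in E(K'(\Etor))$. By Theorem~\ref{thm:torsion}, $P'$ has a positive multiple in $E(K')$, and so does $P$.

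Complete the $\gamma_j$ to a maximal independent family $\gamma_1,\ldots,\gamma_{r'}$ in $E(K')$, and let $m'$ be given by Proposition~\ref{prop:monodromy}(a) for $K'$ and this family. These choices do not depend on $P$. Write $kP=\sum_jk_j\gamma_j$ with $k\geq1$, so that $P-\sum_jk_j(\gamma_j/k)$ is torsion. For $j>r$, there is a monodromy element $\sigma$ over $K'$ with $A(\sigma)=1$, $u_j(\sigma)=(m',0)$, and $u_i(\sigma)=0$ for $i\neq j$. It fixes $L$, hence it fixes $P$. But $\sigma P-P$ has Betti map $(m'k_j/k,0)$, so $m'k_j/k\in\Z$.

Thus the image of $m'P$ in the Euclidean space $(E(K')\otimes\R)/(\Gamma\otimes\R)$ lies in the fixed lattice spanned by $\gamma_{r+1},\ldots,\gamma_{r'}$. Its norm is at most $m'\hh(P)^{1/2}$, so it is $0$ when $c$ is small enough. Then $k_j=0$ for every $j>r$, which means that $P\in\Gdiv$.
\end{proof}

\section{A further question}
Theorem~\ref{thm:main} settles the degree one form of the conjecture for $E/K$, and it applies to each finite extension $L$ of $K(\Gdiv)$. It does not say how $c$ depends on $L$. The strong form of R\'emond's conjecture predicts the following dependence, which we do not prove:

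\begin{question}
Let $\Gamma\subset E(\bar{K})$ have finite rank. Is there a constant $c>0$ such that
$$\hh(P)\geq\frac{c}{[K(\Gdiv)(P):K(\Gdiv)]}$$
for every $P\in E(\bar{K})\setminus\Gdiv$?
\end{question}

\begin{thebibliography}{CDMZ22}

\bibitem[AE12]{AE12} M.~Ab\'ert and G.~Elek, \emph{Dynamical properties of profinite actions}, Ergodic Theory Dynam. Systems \textbf{32} (2012), 1805--1835; arXiv:1005.3188.

\bibitem[Amo16]{Amo16} F.~Amoroso, \emph{On a conjecture of G.~R\'emond}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{15} (2016), 599--608.

\bibitem[AD00]{AD00} F.~Amoroso and R.~Dvornicich, \emph{A lower bound for the height in abelian extensions}, J. Number Theory \textbf{80} (2000), 260--272.

\bibitem[AZ00]{AZ00} F.~Amoroso and U.~Zannier, \emph{A relative Dobrowolski lower bound over abelian extensions}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{29} (2000), 711--727.

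\bibitem[BHV08]{BHV08} B.~Bekka, P.~de~la~Harpe, and A.~Valette, \emph{Kazhdan's property (T)}, Cambridge University Press, 2008.

\bibitem[BLR90]{BLR90} S.~Bosch, W.~L\"utkebohmert, and M.~Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem[CGHX21]{CGHX21} S.~Cantat, Z.~Gao, P.~Habegger, and J.~Xie, \emph{The geometric Bogomolov conjecture}, Duke Math. J. \textbf{170} (2021), 247--277.

\bibitem[Cas76]{Cas76} J.~W.~S. Cassels, \emph{An embedding theorem for fields}, Bull. Austral. Math. Soc. \textbf{14} (1976), 193--198.

\bibitem[CD25]{CD25} S.~Checcoli and G.~A. Dill, \emph{New evidence for R\'emond's generalisation of Lehmer's conjecture}, arXiv:2506.18776.

\bibitem[CDPT26]{CDPT26} A.~Conti, I.~Del~Corso, A.~Plessis, and L.~Terracini, \emph{Small points in radical extensions of number fields}, arXiv:2607.29208.

\bibitem[CDMZ22]{CDMZ22} P.~Corvaja, J.~Demeio, D.~Masser, and U.~Zannier, \emph{On the torsion values for sections of an elliptic scheme}, J. Reine Angew. Math. \textbf{782} (2022), 1--41; arXiv:1909.01253.

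\bibitem[CZ21]{CZ21} P.~Corvaja and U.~Zannier, \emph{Unramified sections of the Legendre scheme and modular forms}, J. Geom. Phys. \textbf{166} (2021), 104266.

\bibitem[ES12]{ES12} G.~Elek and B.~Szegedy, \emph{A measure-theoretic approach to the theory of dense hypergraphs}, Adv. Math. \textbf{231} (2012), 1731--1772.

\bibitem[EHK12]{EHK12} J.~Ellenberg, C.~Hall, and E.~Kowalski, \emph{Expander graphs, gonality, and variation of Galois representations}, Duke Math. J. \textbf{161} (2012), 1233--1275.

\bibitem[Hab13]{Hab13} P.~Habegger, \emph{Small height and infinite nonabelian extensions}, Duke Math. J. \textbf{162} (2013), 2027--2076.

\bibitem[HS90]{HS90} M.~Hindry and J.~H. Silverman, \emph{On Lehmer's conjecture for elliptic curves}, S\'eminaire de Th\'eorie des Nombres, Paris 1988--1989, Progr. Math., vol.~91, Birkh\"auser, 1990, pp.~103--116.

\bibitem[JSX26]{JSX26} Z.~Ji, J.~Song, and J.~Xie, \emph{A geometric approach to the uniform boundedness of $\ell$-primary torsion points}, arXiv:2601.15089.

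\bibitem[R\'em17]{Rem17} G.~R\'emond, \emph{G\'en\'eralisations du probl\`eme de Lehmer et applications \`a la conjecture de Zilber--Pink}, Panor. Synth\`eses, vol.~52, Soc. Math. France, 2017, pp.~243--284.

\bibitem[Sel65]{Sel65} A.~Selberg, \emph{On the estimation of Fourier coefficients of modular forms}, Proc. Sympos. Pure Math., vol.~VIII, Amer. Math. Soc., 1965, pp.~1--15.

\bibitem[SGA1]{SGA1} A.~Grothendieck and M.~Raynaud, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math., vol.~224, Springer, 1971.

\bibitem[Sil94]{Sil94} J.~H. Silverman, \emph{Advanced topics in the arithmetic of elliptic curves}, Grad. Texts in Math., vol.~151, Springer, 1994.

\bibitem[Tro24]{Tro24} F.~Tropeano, \emph{Monodromy of elliptic logarithms: some topological methods and effective results}, arXiv:2402.07741.

\end{thebibliography}

\end{document}
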